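# From Linear Degeneracy Testing to Lower Bounds beyond the log n Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recent algorithms for 3SUM, arithmetic progressions and hypercliques beat exhaustive search. In each of these problems, a constant number of constraints must hold, and every constraint ignores some part of the search space. This is the structure of number-on-forehead communication, where explicit lower bounds have stopped at $\log n$ players since 1989.

We show that exhaustive search can be beaten even for polynomially many constraints. For an absolute constant $\varepsilon>0$, a deterministic protocol with $n^\varepsilon$ players and $n^\varepsilon$ bits of communication can be evaluated on all $2^n$ inputs in $2^n\operatorname{poly}(n)$ time. We deduce that a function in $\mathsf{E}^{\mathsf{NP}}$ requires, for infinitely many $n$, randomized communication $n/(k^{O(1)}\log n)$ with $k$ players, for all $k$ up to $n^{\Omega(1)}$.

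Next, we count the satisfying assignments of depth-two threshold circuits of size $2^{n^\varepsilon}$ in $2^{n-n^\varepsilon}$ time, even with $\mathsf{ACC}$ circuits above and between the two layers. Consequently, $\mathsf{E}^{\mathsf{NP}}$ requires depth-three majority circuits of size $2^{n^{\Omega(1)}}$. Finally, we count $k$-term progressions in any set of $N$ integers of polynomial size in deterministic time $O(N^{2-1/k^{O(1)}})$.

## 1 Introduction

In the 3SUM problem we ask whether a set of $N$ integers contains a solution of $x_1+x_2=x_3$. Allowing any fixed equation in three variables gives 3-variate linear degeneracy testing (3LDT). Dudek, Gawrychowski and Starikovskaya [DGS20] proved that all its non-trivial variants, including the detection of three-term progressions, are subquadratic-equivalent. Alman and Vassilevska Williams [AV26] have now solved 3SUM in truly subquadratic time, so all these variants are truly subquadratic.

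The next case is a system of equations, such as the one describing $k$-term progressions. Dudek et al. [DFG+26] conjectured that detecting these in a subset of $\{1,\dots,N\}$ takes quadratic time for $k\ge4$. This conjecture and the hyperclique hypothesis were refuted by Alman, Li, Pant, Pratt and Williams [ALP+26] and by Fischer [Fis26]. Chan, Itakura, Ma and Yu [CIMY26] also refuted the 3-uniform case of the latter.

These problems share a feature. The $t$-th term of a progression stays fixed when we move in a suitable direction in the plane of all progressions, and each edge of a hyperclique misses one of its vertices. Thus each of the $k$ constraints is blind to a part of the search space. The above results concern constant $k$.

**Question 1.1.** Can we beat exhaustive search when the number of such constraints grows polynomially with the number of bits in a solution?

The same blindness defines the number-on-forehead model of Chandra, Furst and Lipton [CFL83]. Babai, Nisan and Szegedy [BNS92] proved lower bounds of the form $n/2^{O(k)}$ for $k$ players. Obtaining any non-trivial bound for substantially more than $\log n$ players is known as the *$\log n$ barrier*. It is closely tied to circuit complexity [HG91]. For depth-two threshold circuits with unrestricted weights, and for depth-three majority circuits, the published lower bounds that we know of are fixed polynomials, even for $\mathsf{E}^{\mathsf{NP}}$ [KW16, CTW26].

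**Question 1.2.** Can we prove communication lower bounds for polynomially many players, and exponential lower bounds for these circuits?

In this work, we answer Question 1.1 positively, and use the algorithm to answer Question 1.2 for functions in $\mathsf{E}^{\mathsf{NP}}$. We do not obtain hard functions in $\mathsf{NP}$, nor lower bounds for threshold circuits of arbitrary constant depth. The formal statements are in Section 2.

**Related work.** Decompositions of the identity matrix underlie the hyperclique algorithm of [ALP+26], whose authors note that this ingredient is shared with OpenAI's refutation of the Exponential Time Hypothesis. We also use such a decomposition. Our contribution is a way to apply it to many factors at once, losing only a polynomial in their number and spending almost no time per output.

For matrix multiplication we build on OpenAI's proof of $\omega\le9/4$ [Ope26]. Its rectangular extension gives $\omega(1,1,K)\le K+1+1/(4K)$ [Uzn26, ABZ26], and Pass [Pas26] gave a constructive proof of the square bound. We need a uniform algorithm for growing $K$, so we prove a weaker but explicit version.

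The passage from algorithms to lower bounds is due to Williams [Wil14]. Alman and Chen [AC19] adapted it to rigid matrices, and our communication bound follows their strategy of guessing a low-rank proof.

## 2 Technical overview

We write $[k]=\{1,\dots,k\}$ and take logarithms in base 2. The notation $O^*(\cdot)$ hides factors polynomial in $n$. Algorithms run on a RAM and are deterministic unless stated otherwise. A function on $\{0,1\}^n$ *ignores* $B\subseteq[n]$ if it does not depend on the bits in $B$.

**Formal definition of cylinder sums.**

> **CylinderSum**
>
> **Parameters:** Integers $n$, $b$ and $m,R\ge2$.
>
> **Input:** Disjoint blocks $B_1,\dots,B_m\subseteq[n]$ of size at least $b$, and functions $f_t:\{0,1\}^n\times[R]\to\mathbb Z$ with $\operatorname{poly}(n)$-bit values. Each $f_t$ ignores $B_t$ and is given as a table with $2^{n-|B_t|}R$ entries.
>
> **Output:** The values $F(y)=\sum_{\omega\in[R]}\prod_{t=1}^m f_t(y,\omega)$ for all $y\in\{0,1\}^n$.

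We call $F$ a *cylinder sum with $R$ terms*. Direct evaluation takes $O^*(2^nR)$ time. For $m=2$ this is the thin matrix product studied by Coppersmith [Cop82].

**Formal definitions of protocols and circuits.** In a protocol with disjoint blocks $B_1,\dots,B_k$, player $t$ sees all input bits outside $B_t$. The players write bits on a blackboard, and the last bit is the output. The *cost* is the maximum number of bits written. Randomized protocols use public coins and err with probability at most $1/3$. A deterministic protocol of cost $C$ computes a cylinder sum with at most $2^C$ terms and $0/1$ factors: there is one term per accepting transcript, and its $t$-th factor checks the bits written by player $t$.

A *threshold gate* tests a linear inequality with integer weights. A *symmetric gate* depends only on the number of its true input wires. A *bottom gate* reads only literals and constants. Let $\mathcal T_{d,M}$ be the class of depth-$d$ circuits with AND, OR, $\mathrm{MOD}_M$, threshold and symmetric gates, and free negations, in which every path contains at most one threshold or symmetric gate that is not a bottom gate. It contains the depth-$d$ circuits of the form $\mathsf{ACC}\circ\mathsf{THR}\circ\mathsf{ACC}\circ\mathsf{THR}$ with modulus $M$. Size means description length. This is polynomial in the number of gates and inputs, since weights with polynomially many bits always suffice.

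**Our contribution.** All our results rest on the following algorithm.

**Theorem 2.1.** There is a constant $c_0$ such that, for every integer $Q\ge2$, CylinderSum with $b\ge(mQ)^{c_0}\log R$ can be solved in $O^*(2^nR^{1/Q})$ time.

Both $m$ and $Q$ may grow with $n$. For $Q\ge\log R$ the time is $O^*(2^n)$.

To prove this, we view the product as $m$ diagonal operators applied in turn. Between consecutive operators, we write the identity as a low-rank operator plus a combination of swaps. The low-rank part compresses the current vector. The swaps move most of the data ignored by $f_t$ to the positions ignored by $f_{t+1}$. Hence, between two compressions, some data is seen by no factor at all. For all values of this data we apply the same matrix, which fast matrix multiplication does almost for free.

Recall that $\mathsf{E}^{\mathsf{NP}}$ is time $2^{O(n)}$ with an $\mathsf{NP}$ oracle. Our main result passes the $\log n$ barrier for this class.

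**Theorem 2.2.** There are a constant $c$ and a function $f\in\mathsf{E}^{\mathsf{NP}}$ such that the following holds for infinitely many input lengths $n$. For all $2\le k\le n^{1/(2c)}$ and all disjoint blocks of size at least $\lfloor n/(2k)\rfloor$:

1. every deterministic $k$-player protocol for $f$ costs more than $n/k^c$;
2. every randomized $k$-player protocol for $f$ costs more than $n/(k^c\log n)$.

Since cost $n/k+1$ always suffices, the first bound is optimal up to the exponent of $k$. The theorem also gives a polynomial time-space tradeoff. For comparison, the length bound of [BNS92], for a function in $\mathsf P$, is $\Omega(n\log^2n)$.

**Corollary 2.3.** For infinitely many $n$, oblivious branching programs of width $2^{\sqrt n}$ that compute $f$ have length $n^{1+\Omega(1)}$.

We then turn to circuits.

**Theorem 2.4.** For all $d,M\ge2$ there is $\varepsilon>0$ such that the satisfying assignments of a $\mathcal T_{d,M}$ circuit with $n$ inputs and size $2^{n^\varepsilon}$ can be counted in $O(2^{n-n^\varepsilon})$ time.

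**Theorem 2.5.** For all $d,M\ge2$ there are $\delta>0$ and a function in $\mathsf{E}^{\mathsf{NP}}$ such that, for all sufficiently large $n$:

1. no $\mathcal T_{d,M}$ circuit of size $2^{n^\delta}$ computes it on a $\frac12+2^{-n^\delta}$ fraction of the inputs;
2. every majority of $\mathcal T_{d,M}$ circuits computing it has size $2^{n^{\Omega(1)}}$.

In particular, the second bound holds for depth-two threshold circuits and depth-three majority circuits.

Finally, we return to linear equations.

**Theorem 2.6.** Fix $k\ge3$ and nonzero integer linear forms $\lambda_1,\dots,\lambda_k$ in $x=(x_1,x_2)$, with $\lambda_1=x_1$ and $\lambda_2=x_2$. Given sets $S_1,\dots,S_k$ of at most $N$ integers with $O(\log N)$ bits, we can count the $x\in\mathbb Z^2$ with $\lambda_t(x)\in S_t$ for all $t$ in $O(N^{2-1/k^{O(1)}})$ time.

The forms $\lambda_t=(2-t)x_1+(t-1)x_2$ give $k$-term progressions. Here $N$ bounds the number of elements, rather than the universe.

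## 3 Multiplying one matrix by many vectors

In this section, we show that a dense matrix can be applied in almost linear amortized time. From [Ope26] we borrow three ideas: working with polynomial multiplication, combining a product with a transposed product, and separating their shared factor. The cancellation in Lemma 3.1 is in the style of Schönhage [Sch81].

Fix $q\ge2$ and $\nu\ge1$. Let $h=q^2$ and $N=(2q+1)(h+1)$, and work over $\mathbb F=\mathbb F_p$ for a prime $p>4h\nu$. Let $\mathcal P_j\cong\mathbb F^j$ be the polynomials in $t$ of degree less than $j$. For $x\in\mathcal P_2$, let $L(x):\mathcal P_q\to\mathcal P_{q+1}$ be multiplication by $x$, and let $\mathcal L$ be the space of these matrices. A tensor product of matrix spaces is the span of the Kronecker products of their elements. Set $\mathcal K=\mathcal L^{\otimes\nu}\otimes(\mathcal L^{\mathsf T})^{\otimes\nu}$.

**Lemma 3.1.** After $N^{O(\nu)}$ operations of preprocessing, any matrix in $\mathcal K$ can be applied to $\binom{2\nu}{\nu}h^{2\nu}$ vectors in $N^{2\nu}(q\nu)^{O(1)}$ operations.

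*Proof.* Let $\mathcal M$ be the space of matrices $X=(I_h\otimes L(x))\oplus(I_h\otimes L(x')^{\mathsf T})$ with $x,x'\in\mathcal P_2$. The bilinear form of $X$ is
$$\sum_{0\le j<h}\zeta_j(xy_j)+\sum_{0\le j<h}\eta_j(x'z_j),\tag{1}$$
where $y_j,z_j\in\mathcal P_q$ and $\zeta_j,\eta_j$ are functionals on $\mathcal P_{q+1}$. The input vector consists of the $y_j,\eta_j$, and the output is paired with the $\zeta_j,z_j$.

Introduce a variable $u$ and a parameter $\delta$, and set
$$\hat x=x+ux',\qquad \hat y=\sum_{j<h}\delta^{-j}u^jy_j,\qquad \hat z=\sum_{j<h}\delta^ju^jz_j.$$
For $w=\sum_{j=0}^hu^jw_j$ with $w_j\in\mathcal P_{q+1}$, set
$$\hat\zeta(w)=\sum_{j<h}\delta^j\zeta_j(w_j),\qquad\hat\eta(w)=\sum_{j<h}\delta^{-j}\eta_j(w_{j+1}).$$
Then $\hat\zeta(\hat x\hat y)+\hat\eta(\hat x\hat z)$ is a polynomial of degree at most one in $\delta$, with constant term (1).

Consider the grid $G=\{0,\dots,2q\}\times\{0,\dots,h\}$ of $N$ values of $(t,u)$. For $g=(i,j)$ let $\mu_g=(-1)^i\binom{2q}{i}\ne0$. Since $\hat x\hat y\hat z$ has degree less than $2q$ in $t$, we have $\sum_g\mu_g(\hat x\hat y\hat z)(g)=0$. By interpolation, write
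$$\hat\zeta(w)=\sum_ga_gw(g),\qquad\hat\eta(w)=\sum_g\mu_gb_gw(g).$$
Here $a_g$ is linear in the $\zeta_j$ and involves $\delta^0,\dots,\delta^{h-1}$, while $b_g$ is linear in the $\eta_j$ and involves $\delta^{1-h},\dots,\delta^0$. Therefore
$$\sum_g\hat x(g)\big(\hat y(g)+\delta^hb_g\big)\big(a_g+\delta^{-h}\mu_g\hat z(g)\big)=\hat\zeta(\hat x\hat y)+\hat\eta(\hat x\hat z)+\delta^h\sum_g\hat x(g)a_gb_g.$$
The right side is a polynomial in $\delta$ of degree less than $2h$, with constant term (1). In matrix form, $X$ is the constant term of $P(\delta)\Lambda(X)P'(\delta)$. The matrices $P,P'$ do not depend on $X$, and $\Lambda(X)$ is a diagonal $N\times N$ matrix, linear in $X$.

By linearity, every matrix in $\mathcal M^{\otimes2\nu}$ is the constant term of a polynomial $P(\delta)^{\otimes2\nu}\Lambda P'(\delta)^{\otimes2\nu}$ of degree less than $4h\nu$, where $\Lambda$ is diagonal and can be precomputed. We apply this product for $4h\nu$ nonzero values of $\delta$ and interpolate. Applying a Kronecker power one factor at a time takes $O(\nu N^{2\nu+1})$ operations.

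Finally, up to reordering rows and columns, $\mathcal M^{\otimes2\nu}$ consists of block-diagonal matrices with $2^{2\nu}$ independently chosen blocks. Of these, $\binom{2\nu}{\nu}$ range over $I_{h^{2\nu}}\otimes\mathcal K$. We place the given matrix in each of them and set the other blocks to zero. ∎

Next we embed arbitrary matrices in $\mathcal K$. Let $r_0=q+1$ and $r_{i+1}=r_i+\lfloor r_i/q\rfloor$. Since $r_{i+1}-q\ge(r_i-q)(1+1/q)$, we have
$$(1+1/q)^i\le r_i\le(q+1)(1+1/q)^i.$$

**Lemma 3.2.** There is a matrix $T$ such that, for every column vector $\xi\in\mathbb F^{r_\nu}$, we have $\xi\otimes I_{q^\nu}=TX_\xi$ for some $X_\xi\in\mathbb F^{q+1}\otimes\mathcal L^{\otimes\nu}$. Both $T$ and $T^{\mathsf T}$ can be applied in $(q+1)^\nu(q\nu)^{O(1)}$ operations.

*Proof.* Define $\Theta:\mathcal P_q^{\,q+1}\to\mathcal P_{q+1}^{\,q}$ by $\Theta(y_0,\dots,y_q)=(y_{j-1}-ty_j)_{j\in[q]}$. An element of its kernel satisfies $y_0=t^qy_q$, so it is zero. The dimensions are equal, so $\Theta$ is invertible. Thus $\Theta^{-1}$ recovers the $q+1$ multiples $\xi_0y,\dots,\xi_qy$ from the $q$ products $(\xi_{j-1}-t\xi_j)y$.

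Split $r_i$ coordinates into $\lfloor r_i/q\rfloor$ groups of size $q$ and a remainder. Use $\Theta^{-1}$ on each group. On the remainder, use constant multipliers and drop the top coefficient. This gives a block-diagonal matrix $T_i$, with blocks of size $O(q^2)$, such that
$$\mathbb F^{r_{i+1}}\otimes I_q\subseteq T_i\,(\mathbb F^{r_i}\otimes\mathcal L).$$
Let $T$ apply $T_0,\dots,T_{\nu-1}$ in turn, each to the first tensor factor and the next polynomial factor. The intermediate dimensions are $r_iq^i(q+1)^{\nu-i}\le(q+1)^{\nu+1}$, which gives the running time. ∎

**Lemma 3.3.** There is a constant $c_1$ such that, for all $D,q\ge2$, $J\ge D^{c_1q^2}$ and primes $p>c_1q^3\log D$, a $D\times D$ matrix $A$ over $\mathbb F_p$ can be applied to $J$ vectors in $JD^{1+4/q}(q\log D)^{O(1)}$ operations.

*Proof.* Take $\nu=\lceil(q+1)\ln D\rceil$, so that $r_\nu\ge D$, and pad $A$ with zeros. Up to reordering coordinates,
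$$A\otimes I_{q^{2\nu}}=(T\otimes I_{q^\nu})\Big(\sum_{i,j}A_{ij}\,X_{e_i}\otimes X_{e_j}^{\mathsf T}\Big)(I_{q^\nu}\otimes T^{\mathsf T}),$$
where the $e_i$ are unit vectors. The middle factor is a $(q+1)\times(q+1)$ array of matrices from $\mathcal K$, which we find by linear algebra in $N^{O(\nu)}$ operations.

By Lemma 3.1 and $\binom{2\nu}{\nu}\ge4^\nu/(2\nu+1)$, the amortized cost of applying the middle factor is $((q+\frac12)(1+\frac1h))^{2\nu}(q\nu)^{O(1)}$. The outer factors cost $(q(q+1))^\nu(q\nu)^{O(1)}$, which is within the same bound. One application handles $q^{2\nu}$ input vectors. Hence the cost per vector is $(q\nu)^{O(1)}$ times
$$e^{\nu/q+2\nu/q^2}\le e\,D^{(q+1)(q+2)/q^2}\le e\,D^{1+4/q}.$$
The preprocessing and the size of a batch are $N^{O(\nu)}=D^{O(q\log q)}\le J$. ∎

## 4 Evaluating cylinder sums

In this section, we show Theorem 2.1. The outputs have $\operatorname{poly}(n)$ bits. By the Chinese remainder theorem, it suffices to work modulo each of $\operatorname{poly}(n)$ primes of size $\operatorname{poly}(n)$, chosen large enough for the lemmas that we use.

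We start with a low-rank matrix. It is the usual polynomial construction in the style of Frankl and Wilson [FW81]; related constructions appear in [AW17, Hru24].

**Lemma 4.1.** Let $H=\{0,1\}^\ell$ and $p>\ell$. There is a matrix $\Phi\in\mathbb F_p^{H\times H}$ with unit diagonal and rank at most $2^{\ell+1}e^{-\ell/(8m^2)}$, such that $\Phi[\tau,\tau']=0$ whenever $\tau\ne\tau'$ agree in at least $\ell/(2m)$ positions.

*Proof.* Let $d=\lfloor\ell/2-\ell/(4m)\rfloor$. For strings at Hamming distance $a$, let the entry be $0$ if $a$ is odd and $\prod_{j=1}^d(1-a/(2j))$ if $a$ is even. This gives the required diagonal and zeros. The matrix splits into two blocks according to the parity of $\tau$. In each block, the columns are multilinear polynomials in $\tau$ of degree at most $d$. So the rank is at most $2\sum_{j\le d}\binom\ell j$, and Hoeffding's inequality gives the bound. ∎

**Parameters.** Let $\rho=\lceil\log R\rceil$ and $w=\lceil\rho/(6Q)\rceil$. Let $\ell=O(m^2\rho)$ be the least multiple of $2w$ that is at least $8m^2(\rho+1)$. For a large constant $c_2\ge c_1$, set
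$$D=2^{m^2\ell},\qquad q=\lceil8Qm^2\ell/\rho\rceil,\qquad\beta=\lceil c_2q^2m^2\ell/w\rceil,\qquad J=2^{\beta w}.$$
The rank $r$ of $\Phi$ and these parameters satisfy
$$rR\le2^\ell,\qquad J\ge D^{c_2q^2},\qquad8^wD^{4/q}=O(R^{1/Q}).\tag{2}$$
Moreover, $(\beta+1)\ell=O(m^{14}Q^3\rho)$, which is at most $b$ if $c_0$ is large.

Select $\beta\ell$ bits of each block and read them as $\ell$ symbols from $\Gamma=\{0,1\}^\beta$. Together they form an array $z\in Z=\Gamma^{m\times\ell}$, whose $t$-th row comes from $B_t$. Select $\ell$ further bits of $B_1$ as a *tag* $\tau\in H$. We handle each assignment to the remaining bits separately. We are left with functions $f_t(z,\tau,\omega)$, where $f_t$ ignores row $t$ of $z$, and we need to evaluate $F$ in $O^*(|Z|2^\ell R^{1/Q})$ time.

**Operators.** Let $\mathcal S$ be the space of functions on $Z\times H\times[R]$, and let $\Delta_t:\mathcal S\to\mathcal S$ be multiplication by $f_t$. Define index sets $\mathcal I_0=\mathcal I_m=H$ and $\mathcal I_t=[r]\times[R]$ for $0<t<m$. By (2), each has at most $2^\ell$ elements. Let $\mathcal S_t$ be the space of functions on $Z\times\mathcal I_t$. The algorithm stores vectors from the spaces $\mathcal S_t$, and never from the larger space $\mathcal S$.

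For $0<t<m$, let $\sigma_t^\tau:Z\to Z$ exchange the symbols in rows $t$ and $t+1$ in every column $u$ with $\tau(u)=1$. Note that $\sigma_t^\tau\sigma_t^{\tau'}=\sigma_t^{\tau\oplus\tau'}$. Factor $\Phi=\Phi_1\Phi_2$ with inner dimension $r$, in $O^*(2^{O(\ell)})$ time. Define $V_t:\mathcal S\to\mathcal S_t$ and $U_t:\mathcal S_t\to\mathcal S$ by
$$(V_tv)(z,i,\omega)=\sum_\tau\Phi_2[i,\tau]\,v(\sigma_t^\tau z,\tau,\omega),\qquad(U_tx)(z,\tau,\omega)=\sum_i\Phi_1[\tau,i]\,x(\sigma_t^\tau z,i,\omega).$$
Since $\Phi$ has unit diagonal, $E_t=I-U_tV_t$ satisfies
$$(E_tv)(z,\tau,\omega)=-\sum_{\tau'\ne\tau}\Phi[\tau,\tau']\,v(\sigma_t^{\tau\oplus\tau'}z,\tau',\omega).\tag{3}$$
At the two ends, let $(V_0v)(z,\tau)=\sum_\omega v(z,\tau,\omega)$ and $(U_mx)(z,\tau,\omega)=x(z,\tau)$, and let $\sigma_0^\tau,\sigma_m^\tau$ be the identity. For $0\le a<a'\le m$, define
$$K_{a,a'}=V_a\,\Delta_{a+1}E_{a+1}\Delta_{a+2}\cdots E_{a'-1}\Delta_{a'}\,U_{a'}:\ \mathcal S_{a'}\to\mathcal S_a.$$

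**Lemma 4.2.** Each $K_{a,a'}$ can be applied to a vector in $O^*(|Z|2^\ell R^{1/Q})$ time.

*Proof.* Call $\bar\tau=(\tau_{a+1},\dots,\tau_{a'})$ a *path* if consecutive tags agree in fewer than $\ell/(2m)$ positions. Given a path and $z\in Z$, set
$$z_{a+1}=\sigma_a^{\tau_{a+1}}z,\qquad z_{t+1}=\sigma_t^{\tau_t\oplus\tau_{t+1}}z_t\quad(a<t<a'),\qquad z^*=\sigma_{a'}^{\tau_{a'}}z_{a'}.$$
Expanding with (3) and Lemma 4.1 gives
$$(K_{a,a'}x)(z,\cdot)=\sum_{\text{paths }\bar\tau}\Big(\sum_\omega C_{\bar\tau,\omega}\prod_{t=a+1}^{a'}f_t(z_t,\tau_t,\omega)\Big)\,x(z^*,\cdot),\tag{4}$$
where the $C_{\bar\tau,\omega}$ are explicit $\mathcal I_a\times\mathcal I_{a'}$ matrices that do not depend on $z$.

First, we group the paths. A column $u$ is *good* for a path if $\tau_t(u)\ne\tau_{t+1}(u)$ for all $a<t<a'$. At least $\ell/2$ columns are good. If we split $[\ell]$ into intervals of length $2w$, some interval therefore contains a set $W$ of $w$ good columns. Choose the first such set, and give the path the *label* $(W,\tau_{a+1}|_W)$. There are at most $\ell8^w$ labels, and we compute the contribution of each to (4) separately.

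Fix a label. The tags alternate on $W$, so the label determines how all the swaps act on these columns. In each column of $W$, call a cell of $z$ *special* if its symbol lands in row $a+1$ of $z_{a+1}$. The special cells depend only on the label. Since the column is good, this symbol lies in row $t$ of $z_t$ for every $t$, and $f_t$ ignores that row. Hence the matrix in parentheses in (4) does not depend on the special symbols.

Write $z=(s,s',z')$. Here $s\in\Gamma^w$ holds the special symbols, $s'$ holds the other symbols in the columns of $W$, and $z'$ holds the remaining columns. Then $z^*=(\pi(s,s'),z'')$, where $\pi$ is a bijection determined by the label. The array $z''$ depends only on $z'$ and the path, and is obtained by permuting symbols within the columns of $z'$.

Let $\mathcal O$ be an orbit of $z'$ under permutations within columns, so $|\mathcal O|\le(m!)^\ell$. For fixed $s'$ and $\mathcal O$, the contribution of our label is given by a single matrix with rows $\mathcal O\times\mathcal I_a$ and columns $\mathcal O\times\mathcal I_{a'}$. It must be applied to the $J$ vectors
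$$\big(x(\pi(s,s'),z'',j)\big)_{z''\in\mathcal O,\ j\in\mathcal I_{a'}},\qquad s\in\Gamma^w.$$
We pad it to a square matrix of dimension $D'=|\mathcal O|2^\ell\le D$. Building it directly from (4) takes $O^*(D^{O(1)})$ time, which is $O^*(J)$ by (2). By Lemma 3.3, applying it takes $O^*(JD'D^{4/q})$ time.

The sum of $JD'$ over all $s'$ and $\mathcal O$ is $|Z|2^\ell$. Summing over the labels and using (2) proves the claim. ∎

*Proof of Theorem 2.1.* Let $x_m\in\mathcal S_m$ be the all-ones vector, and let $x_a=V_a\Delta_{a+1}\cdots\Delta_mU_mx_m$ for $a<m$. Then $x_0=F$. In this expression for $x_a$, insert $I=U_tV_t+E_t$ between $\Delta_t$ and $\Delta_{t+1}$, and group the terms by the first $t$, if any, at which $U_tV_t$ is chosen. We obtain
$$x_a=\sum_{a'=a+1}^mK_{a,a'}\,x_{a'}.$$
So we can compute $x_{m-1},\dots,x_0$ with $O(m^2)$ applications of Lemma 4.2. ∎

By moving some input bits into the summation index, we beat exhaustive search.

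**Corollary 4.3.** There is a constant $c_3$ with the following property. Let $s\ge1$ and $\kappa\ge2$ be integers with $R\le2^{\kappa s}$ and $b\ge(m\kappa)^{c_3}s$. Given a set $Y$ of $2s$ coordinates, we can compute the sums of $F$ over all subcubes with free coordinates $Y$ in $O^*(2^{n-s})$ total time.

*Proof.* Make the bits in $Y$ part of $\omega$. This leaves $n-2s$ variables, blocks of size at least $b-2s$, and at most $2^{(\kappa+2)s}$ terms. Apply Theorem 2.1 with $Q=\kappa+2$. ∎

## 5 Lower bounds for polynomially many players

In this section, we show Theorem 2.2. By the nondeterministic time hierarchy theorem [Žák83], there is a unary language $L\in\mathsf{NTIME}[2^\nu]\setminus\mathsf{NTIME}[2^\nu/\nu]$. We may work with a RAM, since nondeterministic Turing machines simulate it with polylogarithmic overhead [GS89]. A *projection* is a map in which every output bit is a literal or a constant.

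**Fact 5.1** (Ben-Sasson and Viola [BV14]). Given $1^\nu$, we can compute in polynomial time $n=\nu+O(\log\nu)$, projections $q_1,\dots,q_j:\{0,1\}^n\to\{0,1\}^n$, and a 3CNF formula $\varphi$ such that:

1. if $1^\nu\in L$, then some $\pi:\{0,1\}^n\to\{0,1\}$ satisfies $\varphi(\pi(q_1(z)),\dots,\pi(q_j(z)))$ for all $z$;
2. otherwise, every $\pi$ violates this formula for at least half of all $z$.

By padding, we assume that $n=\nu+\lceil a\log\nu\rceil$ for a constant $a$, so $n$ determines $\nu$.

*Proof of Theorem 2.2.* If $1^\nu\in L$, let $f$ on inputs of length $n$ be the lexicographically first $\pi$ from item 1. On all other lengths, let $f=0$. An $\mathsf{NP}$ oracle finds $\pi$ bit by bit in $2^{O(n)}$ time, so $f\in\mathsf{E}^{\mathsf{NP}}$. Suppose that for all large $n$ some protocol violates the theorem. We show that $L$ can then be recognized too quickly.

Let $M$ be the number of clauses, $\gamma=1/(12M)$ and $s=\lceil n/k^c\rceil\ge\sqrt n$. If the protocol is randomized, reduce its error to $\gamma/2$ by $O(\log n)$ repetitions. By Hoeffding's inequality and a union bound, there are $S=O(n/\gamma^2)$ coin sequences whose average output $F\in[0,1]$ satisfies $|F-\pi|\le\gamma$ on every input. If the protocol is deterministic, take $S=1$. In both cases $SF$ is a cylinder sum with $0/1$ factors and $R=2^{O(s)}$ terms, where the implicit constant does not depend on $c$.

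Our algorithm guesses $k$, $S$, the blocks and the tables of such a sum. For large $c$, the tables have at most $kR\,2^{n-\lfloor n/(2k)\rfloor}\le2^{n-s}$ entries. For a literal of $\varphi$ that refers to $q_i$, let $G(z)=1-F(q_i(z))$ if it is positive, and $G(z)=F(q_i(z))$ if it is negative. Write $G_1,G_2,G_3$ for the three such functions of a clause. The algorithm accepts if
$$\sum_{\text{clauses}}\mathbb E_z\big[(G_1G_2G_3)^2\big]<\frac1{128}.\tag{5}$$

If $1^\nu\in L$ and the guess is correct, then for every clause and every $z$ one factor is at most $\gamma$, and all lie in $[0,1]$. The sum is then at most $M\gamma^2\le1/144$. If $1^\nu\notin L$, take any guess and let $\pi'(y)=1$ exactly when $F(y)\ge1/2$. For at least half of all $z$, some clause is false under $\pi'$, and its three factors are at least $1/2$. All summands are nonnegative, so (5) fails.

It remains to evaluate (5). For each clause, $S^6(G_1G_2G_3)^2$ is a sum of at most $(R+1)^6$ products of $6k$ integer factors. Each factor depends on at most $n-\lfloor n/(2k)\rfloor$ bits of a projection of $z$. It therefore ignores at least $\lfloor n/(2k)\rfloor$ bits of $z$, and these bits are the same in all terms. We greedily choose $6k$ disjoint blocks of size at least $n/(24k^2)$ inside these sets.

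For large $c$, Corollary 4.3 applies with $m=6k$ and $\kappa=O(1)$. The total time is $O^*(2^{n-s})=2^{\nu-\Omega(\sqrt\nu)}$, which contradicts the choice of $L$. ∎

*Proof of Corollary 2.3.* Cut a program of length $n^{1+\varepsilon}$ into $k=\Theta(n^\varepsilon)$ segments, each reading at most $n/2$ variables. Greedily choose disjoint blocks of size $\lfloor n/(2k)\rfloor$ such that segment $t$ does not read block $t$. Player $t$ simulates segment $t$ and announces the resulting state. The cost is $O(k\sqrt n)$, which contradicts Theorem 2.2 for $\varepsilon<1/(2c+2)$. ∎

## 6 Circuits with two layers of threshold gates

In this section, we show Theorems 2.4 and 2.5. We first remove the weights. This step is standard (cf. [Wil18]), and we include the short proof.

**Proposition 6.1.** A threshold gate can be replaced in polynomial time by an OR of ANDs of symmetric gates.

*Proof.* Write the gate as $\sum_{i=1}^ha_ix_i\ge0$, where one input is the constant 1 and all $|a_i|<2^e$. Let $A_j=\sum_i\lfloor a_i/2^j\rfloor x_i$. Then $2A_{j+1}\le A_j\le2A_{j+1}+h$ and $A_e\le0$. By considering the largest $j\le e$ with $A_j\ge0$, we see that $A_0\ge0$ if and only if $0\le A_j\le h$ for some $j\le e$. This is an OR of polynomially many equations. Each equation is an AND of congruences modulo polynomially bounded primes, and each congruence is a symmetric gate with repeated wires.∎**Fact 6.2** (Beigel and Tarui [BT94]; see [Wil14] for the algorithmic form). For all $d,M$ there is a constant $e$ such that the following holds for $s\ge2$. Consider a circuit of size at most $2^s$ that consists of one symmetric gate on top of depth-$d$ circuits with AND, OR and $\mathrm{MOD}_M$ gates. In $2^{s^{O(1)}}$ time we can write it as $h(P(x))$. Here $P$ is a sum of at most $2^{s^e}$ products of at most $s^e$ literals, and $h$ is a $0/1$ table on $\{0,\dots,2^{s^e}\}$.

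The next lemma adapts the sampling and interpolation argument of Alman and Williams [AW15] to blocks of variables.

**Lemma 6.3.** Partition the variables into $k=v^4$ blocks, and let $g$ be a bottom symmetric gate with at most $2^s$ wires. There are integer-valued functions $g_\sigma$, for $\sigma\in[k]^{v^3}$, such that:

1. $g_\sigma$ is a sum of real functions that each depend on at most $(2s+3)v^3$ blocks;
2. $\Pr_\sigma[g_\sigma(y)\ne g(y)]\le2(s+1)e^{-2v}$ for every $y$;
3. $g_\sigma(y)$ has $\operatorname{poly}(s,v)$ bits and is computable in $O^*(2^{\operatorname{poly}(s,v)})$ time.

*Proof.* For $0\le j\le s$, let $a_{ij}$ be bit $j$ of the number of true wires coming from block $i$. Then $g=\psi(N_0,\dots,N_s)$ for some $\psi:\mathbb Z^{s+1}\to\{0,1\}$, where $N_j=\sum_ia_{ij}$. Estimate $N_j$ by $\hat N_j=v\sum_ua_{\sigma_uj}$. By Hoeffding's inequality, $|N_j-\hat N_j|>v^3$ with probability at most $2e^{-2v}$.

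For an integer vector $\alpha$, let $\psi_\alpha$ be the polynomial of degree at most $2v^3$ in each variable that agrees with $\psi$ on the integer box of radius $v^3$ around $\alpha$. By Newton's interpolation formula, it takes integer values at all integer points. Set
$$g_\sigma=\psi_{\hat N}(N)=\sum_\alpha[\hat N=\alpha]\,\psi_\alpha(N).$$
An indicator depends on at most $v^3$ blocks. After expanding $\psi_\alpha(N)$ in the $a_{ij}$, each monomial depends on at most $2v^3(s+1)$ blocks. The three properties follow. ∎

**Lemma 6.4.** For all $d,M$ there is $\varepsilon>0$ such that a circuit of size $2^{n^\varepsilon}$, consisting of a symmetric gate on top of $\mathcal T_{d,M}$ circuits, can be evaluated on all inputs in $O^*(2^n)$ time.

*Proof.* Apply Proposition 6.1, duplicate gates, and insert trivial gates where necessary. The circuit now has constant depth, size at most $2^s$ with $s=O(n^\varepsilon)$, and three layers of symmetric gates: the top gate, the middle gates $G_i$ and the bottom gates $g$. Only AND, OR and $\mathrm{MOD}_M$ gates lie between these layers. Let $D=s^e$ and $T=2^D$. By Fact 6.2, the output is $h(P(G_1,G_2,\dots))$, and $G_i=h_i(P_i)$, where $P_i$ is a polynomial of degree at most $D$ in the bottom gates.

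Set $v=D(2s+3)+1$, and partition the variables evenly into $k=v^4$ blocks. Fix $\sigma$, and replace each $g$ by $g_\sigma$ in $P_i$. We obtain an integer-valued function $w$. It is a sum of functions that each depend on at most $D(2s+3)v^3<k$ blocks.

Let $Z_t$ be the operator that substitutes zeros for block $t$. Then $\prod_t(I-Z_t)w=0$, and telescoping gives
$$w=\sum_{t=1}^kw_t,\qquad w_t=Z_t\prod_{t'<t}(I-Z_{t'})\,w.$$
Each $w_t$ is integer-valued, ignores block $t$, and is computable from at most $2^k$ values of $w$. Taking residues modulo $T+1$, define
$$G_{i,\sigma}=h_i\big(w\bmod(T+1)\big)=\sum_{\alpha\in\{0,\dots,T\}^k}h_i\Big(\sum_t\alpha_t\bmod(T+1)\Big)\prod_{t=1}^k[w_t\equiv\alpha_t].$$
This is a $0/1$-valued cylinder sum with $(T+1)^k$ terms, and so is its negation.

Cylinder sums over the same blocks are closed under sums and products. Hence
$$F=\sum_\sigma P(G_{1,\sigma},G_{2,\sigma},\dots)$$
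is a cylinder sum with $R\le k^{v^3}T(T+1)^{kD}=2^{\operatorname{poly}(s)}$ terms. Its tables can be built in $O^*(2^{n-\lfloor n/k\rfloor+\operatorname{poly}(s)})$ time. For small $\varepsilon$ this is $O^*(2^n)$, and Theorem 2.1 with $Q=\lceil\log R\rceil$ evaluates $F$ in $O^*(2^n)$ time.

For any fixed input, the probability over $\sigma$ that some $g_\sigma$ is wrong is at most $2^{s+1}(s+1)e^{-2v}<1/(2T)$. Every summand of $F$ lies in $[0,T]$. So the integer nearest to $F/k^{v^3}$ is $P(G_1,G_2,\dots)$, and applying $h$ gives the output. ∎

*Proof of Theorem 2.4.* Let $u=\lceil2n^\varepsilon\rceil$, and make one copy of the circuit for each assignment to its first $u$ inputs. Every bit of the number of accepting copies is a symmetric function of the copies. For small $\varepsilon$, Lemma 6.4 evaluates these $u+1$ bits on all assignments to the other inputs in $O^*(2^{n-u})$ time. We then add up the counts. ∎

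**Fact 6.5** (Chen, Lyu and Williams [CLW20]). Let $\mathcal C$ be a circuit class closed under negations and projections. Suppose that, for some $\varepsilon>0$, we can deterministically count in $2^{n-n^\varepsilon}$ time the satisfying assignments of an AND of four $\mathcal C$ circuits of size $2^{n^\varepsilon}$. Then there are $\delta>0$ and a function in $\mathsf{E}^{\mathsf{NP}}$ that, for all sufficiently large $n$, no $\mathcal C$ circuit of size $2^{n^\delta}$ computes on a $\frac12+2^{-n^\delta}$ fraction of the inputs.

*Proof of Theorem 2.5.* An AND of $\mathcal T_{d,M}$ circuits lies in $\mathcal T_{d+1,M}$. So Theorem 2.4 and Fact 6.5 give a function $f$ satisfying item 1.

For item 2 we use the discriminator argument [HMP+93]. If $f=[\sum_{i=1}^jC_i\ge\theta]$ for an integer $\theta\in[j]$, then
$$(2f-1)\Big(\sum_iC_i-\theta+\tfrac12\Big)\ge\tfrac12$$
on every input. By averaging, some $C_i$, its negation or a constant agrees with $f$ on a $\frac12+\Omega(1/j)$ fraction of the inputs. This contradicts item 1 if the total size is at most $2^{n^{\delta/2}}$. ∎

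## 7 Systems of linear equations

In this section, we show Theorem 2.6. We first count the zeros of a sum whose summands ignore blocks.

**Lemma 7.1.** There is a constant $c_4$ with the following property. Let $m\ge2$ and $s\ge1$, and let $w_1,\dots,w_m:\{0,1\}^n\to\mathbb Z$ ignore disjoint blocks of size at least $m^{c_4}s$. Suppose that their values are available in $O^*(1)$ time each, and that $w=\sum_tw_t$ always has at most $2^s$ bits. Then we can count the zeros of $w$ in $O^*(2^{n-s})$ time.

*Proof.* Let $\Pi$ be the set of the first $2^{3s+1}$ primes, all smaller than $2^{8s}$, and let $F=\sum_{p\in\Pi}[w\equiv0\pmod p]$. Enumerating the residues of $w_1,\dots,w_m$ writes $F$ as a cylinder sum with at most $2^{10ms}$ terms. For large $c_4$, we can build its tables and apply Corollary 4.3 in $O^*(2^{n-s})$ time.

In a subcube of $2^{2s}$ points, each zero of $w$ contributes $|\Pi|$. The other points together contribute at most $2^{2s}2^s<|\Pi|$. Integer division by $|\Pi|$ therefore gives the number of zeros in the subcube. ∎

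*Proof of Theorem 2.6.* We first pass to a convolution problem, using the deterministic hashing of Chan and He [CH20]. Greedily choose two distinct primes in $[\sqrt N,2\sqrt N]$, each time minimizing the number of pairs within a set that remain congruent modulo the chosen primes. Let $M$ be their product. A nonzero difference has $O(1)$ prime divisors in this range, so $O(N\log^2N)$ pairs remain congruent modulo $M$. This takes $\tilde O(N^{3/2})$ time, where $\tilde O$ hides polylogarithmic factors.

For a parameter $g$, call an element *heavy* if its set contains more than $g$ elements with the same residue. There are $\tilde O(N/g)$ heavy elements. The value of $\lambda_t$, together with a suitable one of $x_1$ and $x_2$, determines $x$. So we can list the solutions that use a heavy element in $\tilde O(N^2/g)$ time.

Split the remaining elements of each set into $g$ subsets with distinct residues, obtaining $g^k$ instances. In one such instance, let $A_t[j]$ be the element of the $t$-th set that is congruent to $j$ modulo $M$, if it exists. Solutions correspond to the points $x\in[0,M)^2$ for which all $A_t[\lambda_t(x)]$ exist and
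$$A_t[\lambda_t(x)]=\lambda_t(A_1[x_1],A_2[x_2])\qquad(t\ge3).$$
Represent a missing entry by zero together with a flag that is required to vanish. Combining all these equations with large multipliers gives one equation $\sum_tw_t(\lambda_t(x))=0$, where the $w_t$ have $O(\log N)$-bit values.

Next we tile the plane with one direction per form, as in the usual reduction from progressions to hypercliques. Choose an integer linear form $\phi$ that is not proportional to any $\lambda_t$. Choose $d_t\in\mathbb Z^2$ with $\lambda_t(d_t)=0$ and $\phi(d_t)=e$, for a common positive integer $e$. Let $b=\lfloor\log M/(2k)\rfloor$ and $n=kb$. For each $x^0\in\mathbb Z^2$ with $\phi(x^0)\bmod e2^n\in[0,e)$, consider the tile
$$\Big\{x^0+\sum_{t=1}^ky_t\,2^{(t-1)b}d_t\ :\ 0\le y_t<2^b\Big\}.$$
The value of $\phi$ on the offset runs through $0,e,\dots,(2^n-1)e$ exactly once, so the tiles partition $\mathbb Z^2$.

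The tiles have diameter $O(\sqrt M)$. Those that cross the boundary of $[0,M)^2$ contain $O(M^{3/2})$ points, which we check directly. There are at most $M^2/2^n$ interior tiles. On each of them, $w_t(\lambda_t(x))$ ignores the bits of $y_t$, so Lemma 7.1 applies with $s=\lfloor b/k^{c_4}\rfloor$.

The total time is
$$\tilde O\big(N^2/g+g^k(N^{3/2}+N^2/2^s)\big).$$
Choosing $g=\lceil2^{s/(k+1)}\rceil$ gives $O(N^{2-1/k^{O(1)}})$. ∎
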